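# The logarithmic friction law for the Navier–Stokes equation on thin periodic domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a fluid sheared between two walls, with a short period in the direction in which the walls move. If this period is at most a small multiple of $(\nu/U)\log Re$, then every steady solution of the three-dimensional Navier–Stokes equation, whatever its size, has wall stress at most $cU^2/(\log Re)^2$. This is the scaling of the Prandtl–von Kármán law, and the known upper bounds lack the logarithm. The proof begins with flows that do not depend on the thin coordinate. For these we obtain the sharp bound $Nu\le c\,Pe^{2/3}/(\log Pe)^{4/3}$ on steady planar transport, as conjectured by Kumar. This also gives logarithmic bounds for steady convection rolls and Taylor vortices. Finally, if the period is less than $8\pi\nu/U$, every Leray–Hopf solution becomes smooth and tends to the laminar flow.

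*Key words:* Navier–Stokes equation, thin domain, energy dissipation, optimal heat transport.

## §1. Introduction

Much of the theory of the Navier–Stokes equation concerns how large the gradient of the velocity can become. In two dimensions it stays finite. In three dimensions, if a smooth force is allowed, it need not: see [O], and the simplified proof in [LR]. For background we refer to [CF].

Thin domains lie between the two cases. Raugel and Sell [RS] proved global regularity on domains of small thickness $\epsilon$ for large sets of data. Montgomery-Smith [M] treated the periodic problem as a perturbation of the flows that are independent of the thin coordinate. In such a flow the third component is a scalar stirred by a planar flow, and the growth of its gradient is what limits his estimates. Larger data were later allowed by Iftimie and Raugel [IR], Kukavica and Ziane [KZ], and Zhao [Z].

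All these theorems restrict the size of the data and of the force. Some restriction is unavoidable, since a rescaled copy of the singular solution fits inside any thin domain. It is therefore natural to ask what thinness still gives when the solution is allowed to be of any size.

We study this for flow driven by a moving wall, where the size of the gradient is a long-standing problem in its own right. The mean square gradient is measured by the stress $\tau$ on the wall. If the wall has speed $U$, the bounds of Busse [B] and of Doering and Constantin [DC] give $\tau\le cU^2$ at large Reynolds number $Re$. The empirical law of Prandtl and von Kármán [SG] is $\tau\sim U^2/(\log Re)^2$. Optimizing the method of [DC] improves only the constant [PK]. We obtain the missing factor for steady flows on thin domains.

Let $\Omega_\epsilon=(\mathbf R/l\mathbf Z)\times[0,h]\times(\mathbf R/\epsilon\mathbf Z)$, with coordinates $x,y,z$. The equation is
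$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\beta\,(0,-u_3,u_2),\qquad \operatorname{div}u=0,\tag{1}$$
with periodic pressure and the boundary conditions
$$u=0\ \text{ at } y=0,\qquad u=(0,0,U)\ \text{ at } y=h.\tag{2}$$
The case $\beta=0$ is plane Couette flow. The last term in (1) lets the channel rotate about the $x$ axis, which gives the narrow gap form of Taylor–Couette flow. Put $Re=Uh/\nu$.

We call a smooth solution *steady* if it depends only on $x$, $y$ and $z-Vt$ for some constant $V$. Thus waves travelling in the thin direction are included. For such a solution, $\tau$ denotes the mean of $\nu\partial_yu_3$ over either wall.

The letter $c$ stands for a large positive constant that may change from line to line. It is absolute unless we say otherwise. In particular it does not depend on $l$.

**Theorem 1.** *Suppose that $Re\ge2$, $|\beta|\le U/h$, and*
$$\epsilon\le c^{-1}\,\frac{\nu}{U}\,\log Re .$$
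*Then every steady solution of (1) and (2) satisfies*
$$\tau\le\frac{c\,U^2}{(\log Re)^2}.$$
*Equivalently, the mean rate of energy dissipation is at most $cU^3/(h(\log Re)^2)$.*

By rescaling we may take $h=\nu=1$, so that $Re=U$, and we do so from now on. We write $\langle f\rangle$ for the mean value of $f$ over its domain, and $\|f\|=\langle|f|^2\rangle^{1/2}$. Let $S=(\mathbf R/l\mathbf Z)\times[0,1]$ be the cross-section.

As in [M], we start with flows that do not depend on $z$. The next theorem places no condition on the force that produces the planar flow.

**Theorem 2.** *Let $r$ be a smooth divergence-free vector field on $S$ that vanishes on both walls, with $\|\nabla r\|\le Pe$ and $Pe\ge2$. Let*
$$r\cdot\nabla s=\Delta s,\qquad s=0\ \text{ at } y=0,\qquad s=1\ \text{ at } y=1 .$$
*Then $Nu=\|\nabla s\|^2$ satisfies*
$$Nu\le c\,\frac{Pe^{2/3}}{(\log Pe)^{4/3}} .$$

Both exponents are sharp. Tobasco and Doering [TD], [DT] constructed steady planar flows that attain this rate, while the upper bound available to them was $cPe^{2/3}$. Kumar [K] showed that steady flows in three dimensions do attain $Pe^{2/3}$. He conjectured that in two dimensions the logarithm is forced by topology, since rising and falling streams cannot branch without obstructing each other. Theorem 2 confirms this, and we know of no earlier proof. His example also shows that the logarithm is a two-dimensional effect, so thinness is essential to our argument.

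The same estimate applies to two classical problems.

**Corollary 3.** *(i) Every smooth, steady, horizontally periodic solution of the two-dimensional Rayleigh–Bénard problem with no-slip isothermal plates and $Ra\ge4$ satisfies*
$$Nu\le c\,Ra^{1/2}/(\log Ra)^2,$$
*whatever the Prandtl number.*

*(ii) Let two coaxial cylinders of radii $\rho_0$ and $\rho_0+1$ rotate with angular velocities that differ by $Re\ge2$. For every smooth, steady, axisymmetric, axially periodic Navier–Stokes flow between them, the torque per unit length is at most $c\,Re^2/(\log Re)^2$. Here $c$ depends only on $\rho_0$.*

At fixed Prandtl number, the best scaling we know of in the literature for (i) is Howard's $Ra^{1/2}$ [H]. The bound $Ra^{5/12}$ of [WD] needs stress-free plates. For (ii) the known bound is $cRe^2$ [C]. Those results also hold for time averages of unsteady flows, whereas ours do not.

For shorter periods we can treat all solutions, steady or not.

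**Theorem 4.** *Suppose that $\beta=0$ and $U\epsilon<8\pi\nu$. Then every Leray–Hopf solution of (1) and (2) is smooth for all large $t$, and converges exponentially in $L_2$ to the laminar flow $(0,0,Uy)$.*

Here Leray–Hopf solutions are required to satisfy the energy inequality for $u-(0,0,Uy)$ from time $0$ and from almost every later time.

Theorem 4 gives global stability for $Re<8\pi/\epsilon$. The energy method gives it only for $Re$ below about $82.6$, and a short period does not help, because the critical disturbances are independent of $z$ [J]. For two-dimensional disturbances the energy threshold has been passed with computer assistance [FGC], [IAF]. Theorem 4 is a rigorous counterpart, with a much smaller constant, of the observation of Jiménez and Moin [JM] that turbulence dies out when the period is too few viscous lengths.

Let us be plain about what is not proved. Theorem 1 says nothing about unsteady flows or longer periods, so the friction law for turbulent flow remains open. When $\beta=0$, we do not show that non-laminar steady states exist in the range covered by Theorem 1. When $\beta(U-\beta)$ is large, they exist for every $\epsilon$ and suitable $l$: the $z$-independent problem is then the Bénard problem with Rayleigh number $\beta(U-\beta)$, and the solutions are its rolls [R].

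We finish this section with notation and two standard facts. Let $Pu$ be the mean of $u$ in $z$. Write
$$Pu=(r_1,r_2,s),\qquad w=u-Pu,\qquad w_\perp=(w_1,w_2),\qquad \Sigma=P(w_3w_\perp).$$
The fields $r$ and $w$ are divergence-free and vanish on the walls. Averaging the third component of (1) gives
$$\partial_ts+r\cdot\nabla(s-\beta y)+\operatorname{div}\Sigma=\Delta s.\tag{3}$$
There is a stream function $\psi$, periodic in $x$, with
$$r=\nabla^\perp\psi=(\psi_y,-\psi_x),\qquad \psi=0\ \text{ at } y=0,\qquad \nabla\psi=0\ \text{ on both walls}.\tag{4}$$
In particular $\psi$ is constant at $y=1$, and $\|\nabla^2\psi\|=\|\nabla r\|$.

The first fact is Poincaré's inequality in the thin direction,
$$P|w_i|^2\le(\epsilon/2\pi)^2\,P|\partial_zw_i|^2\qquad(i=1,2,3).\tag{5}$$

For the second, let $F$ be a smooth divergence-free field on $S$. The mean of $F_2$ over a line $y=\text{const}$ does not depend on the line. Call it the *flux* $\tau$ of $F$. If $\eta$ is Lipschitz and constant on each wall, then
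$$\langle F\cdot\nabla\eta\rangle=\tau\,[\eta],\qquad\text{where } [\eta]=\eta|_{y=1}-\eta|_{y=0}.\tag{6}$$

## Steady Flows Independent of $z$

The classical bounds amount to using (6) with a function of $y$ alone. Test functions built from the stream function are familiar from the study of cellular flows [FP], and [DT] works with a variational principle over general test functions. The new point here is the choice
$$\eta=\log(1+\lambda y+\psi^2).$$
It spreads the passage from one wall to the other evenly over about $\log\lambda$ scales of $\psi$. We include in the next lemma an extra function $m$, which is zero in this section and is needed for Theorem 1.

**Lemma 5.** *Let $\psi$ be smooth and satisfy (4), and let $E\ge\max\{2,\|\nabla^2\psi\|\}$. Put*
$$B=(E\log E)^{1/3},\qquad \lambda=2+(E^2/\log E)^{1/3},\qquad a(y)=(1+\lambda y)^{1/2}.$$
*Let $m\ge0$ be a Lipschitz function on $S$ that vanishes on the walls, and put*
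$$\eta=\log(\psi^2+a^2+m^2).$$
*Then $\eta$ is constant on each wall, and for every smooth function $T$ on $S$,*
$$[\eta]\ge c^{-1}\log E,\tag{7.1}$$
$$\|\nabla\eta\|\le c\,(B+\|\nabla m\|),\tag{7.2}$$
$$|\langle T\,r\cdot\nabla\eta\rangle|\le c\,(B\,\|T_x\|+\|\nabla m\|\,\|\nabla T\|).\tag{7.3}$$

*Proof.* Let $J=\log(1+\lambda)$. Since $E\ge2$, the number $J$ is comparable to $\log E$, and $\lambda$ is comparable to $(E^2/\log E)^{1/3}$. We have $\|1/a\|^2=J/\lambda$ and $a'=\lambda/(2a)$. Hence
$$\|a'\|^2=\tfrac14\lambda J\le cB^2,\qquad E\,\|1/a\|=E\,(J/\lambda)^{1/2}\le cB^2.\tag{8}$$

At $y=0$ we have $\eta=0$. At $y=1$ it is a constant that is at least $J$. This gives (7.1).

Let $b=(a^2+m^2)^{1/2}$, so that $\eta=\log(\psi^2+b^2)$. Then
$$b\ge a\ge1,\qquad |b_x|\le|m_x|,\qquad |b_y|\le a'+|m_y|,\tag{9}$$
and therefore
$$|\nabla\eta|\le\frac{2|\nabla\psi|}{(\psi^2+a^2)^{1/2}}+2|\nabla b| .$$
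By (8) and (9), $\|\nabla b\|\le cB+\|\nabla m\|$. So (7.2) follows once we show that
$$I=\Big\langle\frac{|\nabla\psi|^2}{\psi^2+a^2}\Big\rangle\le cB^2 .$$

Consider $g=a^{-1}\arctan(\psi/a)$. Its gradient is
$$\nabla g=\frac{\nabla\psi}{\psi^2+a^2}+g_a\,a'\,(0,1),\qquad g_a=-\frac{\arctan(\psi/a)}{a^2}-\frac{\psi}{a(\psi^2+a^2)} .$$
We have $|g|\le2/a$, $|g_a|\le3/a^2$ and $a'\le a/(2y)$. Take the dot product with $\nabla\psi$ and integrate by parts. There are no boundary terms, by (4), and we get
$$I=-\langle g\,\Delta\psi\rangle-\langle g_a\,a'\,\psi_y\rangle\le c\,\Big\langle\frac1a\Big(|\Delta\psi|+\frac{|\psi_y|}{y}\Big)\Big\rangle .$$
Since $\psi_y=0$ at $y=0$, Hardy's inequality gives $\|\psi_y/y\|\le2\|\psi_{yy}\|$. Thus $I\le cE\|1/a\|\le cB^2$ by (8).

For (7.3), introduce the angle $\theta=2\arctan(\psi/b)$. Because $\nabla^\perp\psi\cdot\nabla\psi=0$ and $\nabla^\perp b\cdot\nabla b=0$,
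$$r\cdot\nabla\eta=\frac{2b}{\psi^2+b^2}\,\nabla^\perp\psi\cdot\nabla b=\nabla^\perp\theta\cdot\nabla b .$$
The function $b$ is constant on each wall. So we may integrate by parts without boundary terms:
$$\langle T\,r\cdot\nabla\eta\rangle=-\langle\theta\,(T_yb_x-T_xb_y)\rangle .$$
Now $|\theta|\le\pi$, and (7.3) follows from (8) and (9). Q.E.D.

**Lemma 6.** *Let $\psi$ and $E$ be as in Lemma 5. Suppose that $T$ and $q$ are smooth, and that $F=q-T\nabla^\perp\psi$ is divergence-free with flux $\tau$. Then*
$$|\tau|\le c\,(\|q\|+\|T_x\|)\,\frac{E^{1/3}}{(\log E)^{2/3}} .$$

*Proof.* Use (6) with the function $\eta$ of Lemma 5 and $m=0$. This gives
$$c^{-1}|\tau|\log E\le\|q\|\,\|\nabla\eta\|+|\langle T\,r\cdot\nabla\eta\rangle|\le cB\,(\|q\|+\|T_x\|).$$
Q.E.D.

*Proof of Theorem 2.* The field $F=\nabla s-sr$ is divergence-free. Taking $\eta=s$ in (6) shows that its flux is $\|\nabla s\|^2=Nu$. Lemma 6, with $q=\nabla s$, $T=s$ and $E=Pe$, gives
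$$Nu\le c\,Nu^{1/2}\,Pe^{1/3}(\log Pe)^{-2/3},$$
which is the assertion. Q.E.D.

*Proof of Corollary 3.* (i) The equations are
$$Pr^{-1}\,r\cdot\nabla r+\nabla p=\Delta r+Ra\,(0,T),\qquad r\cdot\nabla T=\Delta T,$$
with $T=1$ at $y=0$ and $T=0$ at $y=1$. The energy identity reads $\|\nabla r\|^2=Ra\,(Nu-1)$, where $Nu=\|\nabla T\|^2\ge1$. Apply Theorem 2 to $s=1-T$, with $Pe^2=Ra\,Nu\ge Ra$. We obtain
$$Nu\le c\,(Ra\,Nu)^{1/3}(\log Ra)^{-4/3},$$
and (i) follows.

(ii) Let $x$ be the axial coordinate and $\rho=\rho_0+y$ the radius. Let $u_x,u_\rho,u_\phi$ be the cylindrical components of the velocity. Gradients and means are taken on $S$, and constants may depend on $\rho_0$. Write
$$\rho\,(u_x,u_\rho)=\nabla^\perp\psi,\qquad T=\rho u_\phi,\qquad q=\rho^3\,\nabla(u_\phi/\rho).$$
The azimuthal equation says that $q-T\nabla^\perp\psi$ is divergence-free. If $\tau$ is its flux, then the torque per unit length is $2\pi|\tau|$. The energy identity is
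$$\Big\langle\rho^3|\nabla(u_\phi/\rho)|^2+\rho\,|\nabla(u_x,u_\rho)|^2+u_\rho^2/\rho\Big\rangle=|\tau|\,Re .$$
Since $q_1=\rho T_x$, the three numbers $\|q\|$, $\|T_x\|$ and $\|\nabla^2\psi\|$ are all at most $E=c\,(|\tau|Re)^{1/2}$.

If $|\tau|\le Re$ there is nothing to prove. Otherwise $E\ge Re$, and Lemma 6 gives
$$|\tau|\le c\,(|\tau|Re)^{2/3}(\log Re)^{-2/3}.$$
This is (ii). Q.E.D.

## Proof of Theorem 1

We repeat the argument of the last section, now with the stress $\Sigma$ present. The difficulty is that $\langle\Sigma\cdot\nabla\eta\rangle$ is a cubic expression, and the dissipation might be concentrated near a few points. We choose $m$ so that $\eta$ has bounded mean oscillation at scale $\epsilon$, even near such points.

Assume that $\epsilon\le1/4$. We may also assume that $l\ge1$, by replacing $l$ with a multiple of itself. For $X=(x,y)$ define
$$M(X)^2=\epsilon^{-2}\int_{\mathbf R\times[0,1]}e^{-|X-Y|/\epsilon}\,|\nabla^2\psi(Y)|^2\,dY,$$
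$$\delta(y)=\min\{y,\,1-y,\,\epsilon\},\qquad m=\epsilon\,\delta\,M .$$
Then $|\nabla M|\le M/(2\epsilon)$ and $\|M\|\le c\|\nabla^2\psi\|$. Hence $m$ is Lipschitz, vanishes on the walls, and satisfies
$$\|\nabla m\|\le c\,\epsilon\,\|\nabla^2\psi\|.\tag{10}$$

**Lemma 7.** *With this choice of $m$, the function $\eta$ of Lemma 5 satisfies*
$$|\langle\Sigma\cdot\nabla\eta\rangle|\le c\,\epsilon\,\|\nabla w\|^2 .$$

*Proof.* Let $D\subset S$ be a rectangle whose sides lie between $\epsilon$ and $4\epsilon$. Norms on $D$ are taken with respect to area, without normalization. We first show that there is a number $\eta_D$ with
$$\|\eta-\eta_D\|_{L_4(D)}\le c\,\epsilon^{1/2}.\tag{11}$$

The definition of $M$ gives
$$\sup_DM\le c\,\inf_DM,\qquad \|\nabla^2\psi\|_{L_2(D)}\le c\,\epsilon\,\inf_DM .$$
By the Sobolev and Poincaré inequalities there is an affine function $A$ with
$$\sup_D|\psi-A|\le c\,\epsilon\,\|\nabla^2\psi\|_{L_2(D)}\le c\,\epsilon^2\sup_DM .$$
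Put $K=\epsilon^2\sup_DM+\sup_Da$. On $D$ we then have the upper bound
$$e^{\eta/2}\le c\,\big(\sup_D|A|+K\big).$$

For a lower bound, note that at each point of $D$
$$\epsilon^2\sup_DM\le c\,\frac\epsilon\delta\,m,\qquad \sup_Da^2\le1+\lambda(y+4\epsilon)\le5\,\frac\epsilon\delta\,a^2 .$$
Also $|A|\le|\psi|+cK$ and $\epsilon/\delta\ge1$. Therefore
$$|A|+K\le c\,\frac\epsilon\delta\,e^{\eta/2}.$$

Set $\eta_D=2\log(\sup_D|A|+K)$. The two bounds give
$$|\eta-\eta_D|\le c+2\log\frac\epsilon\delta+2\log\frac{\sup_D|A|}{|A|},$$
where the last term is omitted if $A\equiv0$. The fourth power of each term on the right has bounded mean over $D$. For the last term this is Lemma 8 in the Appendix. This proves (11).

Next let $W=(P|w|^2)^{1/2}$ and $G=(P|\nabla w|^2)^{1/2}$. Then
$$|\nabla W|\le G,\qquad |\Sigma|\le W^2,\qquad |\operatorname{div}\Sigma|\le cWG,$$
and $W\le\epsilon G$ by (5). The Sobolev inequality on $D$ yields
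$$\|W\|_{L_4(D)}\le c\,\epsilon^{1/2}\big(\|\nabla W\|_{L_2(D)}+\epsilon^{-1}\|W\|_{L_2(D)}\big)\le c\,\epsilon^{1/2}\|G\|_{L_2(D)}.\tag{12}$$

Cover $S$ by such rectangles $D$, with bounded overlap, and take a subordinate partition of unity $\varphi_D$ with $|\nabla\varphi_D|\le c/\epsilon$. Then $|\operatorname{div}(\varphi_D\Sigma)|\le cWG$, and $\Sigma$ vanishes on the walls. So by Hölder's inequality, (11) and (12),
$$\Big|\int\varphi_D\,\Sigma\cdot\nabla\eta\Big|=\Big|\int(\eta-\eta_D)\operatorname{div}(\varphi_D\Sigma)\Big|\le c\,\|\eta-\eta_D\|_{L_4(D)}\|W\|_{L_4(D)}\|G\|_{L_2(D)}\le c\,\epsilon\,\|G\|_{L_2(D)}^2 .$$
Summing over $D$ proves the lemma. Q.E.D.

*Proof of Theorem 1.* The hypothesis on $\epsilon$ implies that $\epsilon\le1/4$. For a steady solution, $r$, $s$ and $\Sigma$ do not depend on $t$. Put $T=s-\beta y$. By (3), the field
$$F=\nabla s-T\,r-\Sigma$$
is divergence-free. Evaluating it on a wall shows that its flux is the wall stress $\tau$.

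Let $E=\|\nabla u\|$. The kinetic energy is constant in time and the rotation term does no work, so
$$E^2=U\tau.\tag{13}$$
Since $\langle s_y\rangle=U$, we have $E\ge U\ge2$, and hence $|\beta|\le E$. Thus $\|\nabla^2\psi\|$, $\|\nabla s\|$ and $\|\nabla w\|$ are at most $E$, and $\|\nabla T\|\le2E$.

Insert the function $\eta$ of Lemma 7 into (6). By Lemma 5, (10) and Lemma 7,
$$c^{-1}\tau\log E\le|\langle\nabla s\cdot\nabla\eta\rangle|+|\langle T\,r\cdot\nabla\eta\rangle|+|\langle\Sigma\cdot\nabla\eta\rangle|\le c\,(EB+\epsilon E^2).$$
With (13), this says that for an absolute constant $c_1$,
$$\tau\log E\le c_1\,(U\tau)^{2/3}(\log E)^{1/3}+c_1\,\epsilon U\tau .$$
If $\epsilon U\le(2c_1)^{-1}\log U$, the last term is at most half of the left side. Then
$$\tau\le\frac{(2c_1)^3\,U^2}{(\log E)^2}\le\frac{(2c_1)^3\,U^2}{(\log U)^2}.$$
The statement about dissipation follows from (13). Q.E.D.

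## Proof of Theorem 4

The usual energy estimate subtracts a fixed background profile from $u$. Here we subtract a profile that moves with the solution, namely the truncation
$$\sigma=\min\{\max\{s,0\},U\}.$$
Stirring by $r$ does not change the distance from $s$ to $\sigma$. The remaining term will need only a bound on $\sigma$, and none on its gradient. In this section constants may depend on $l$, $\epsilon$ and $U$.

Let $v=u-(0,0,Uy)$ and $s'=s-Uy$. Ladyzhenskaya's inequality on $S$, applied to $(P|w|^2)^{1/2}$, gives
$$\|\Sigma\|\le c\,\|w\|^{}\,\|\nabla w\|.\tag{14}$$
It also shows that $rs$ is square integrable in space and time on bounded time intervals. So (3) holds with $s'\in L_2(H^1_0)$ and $\partial_ts'\in L_2(H^{-1})$, locally in time. We may therefore test (3) with $s'$ and with $s-\sigma$, both of which vanish on the walls. The results are
$$\tfrac12\partial_t\|s'\|^2=-\|\nabla s'\|^2-U\langle r_2s'\rangle+\langle\Sigma\cdot\nabla s'\rangle,\tag{15}$$
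$$\tfrac12\partial_t\|s-\sigma\|^2=-\|\nabla(s-\sigma)\|^2+\langle\Sigma\cdot\nabla(s-\sigma)\rangle.\tag{16}$$
The energy inequality for $v$ is
$$\tfrac12\partial_t\big(\|r\|^2+\|s'\|^2+\|w\|^2\big)\le-\|\nabla r\|^2-\|\nabla s'\|^2-\|\nabla w\|^2-U\langle r_2s'\rangle-U\langle\Sigma_2\rangle.\tag{17}$$
Here and below, such inequalities are understood in integrated form, starting from $0$ or from almost any later time.

Subtract (15) from (17) and add (16). Writing
$$\Phi=\|r\|^2+\|w\|^2+\|s-\sigma\|^2,\qquad \Psi=\|\nabla r\|^2+\|\nabla w\|^2+\|\nabla(s-\sigma)\|^2,$$
we obtain
$$\tfrac12\partial_t\Phi\le-\Psi-\langle\Sigma\cdot\nabla\sigma\rangle .$$

Now $w$ is divergence-free, $\sigma$ does not depend on $z$, and $P(w_3\partial_zw_3)=0$. Let $\nabla_\perp$ denote the gradient in $x$ and $y$. Then
$$-\langle\Sigma\cdot\nabla\sigma\rangle=\big\langle(\sigma-\tfrac12U)\,w_\perp\cdot\nabla_\perp w_3\big\rangle .$$
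Since $|\sigma-\frac12U|\le\frac12U$, inequality (5) bounds this by
$$\frac U2\cdot\frac{\epsilon}{2\pi}\,\|\partial_zw_\perp\|\,\|\nabla_\perp w_3\|\le\frac{U\epsilon}{8\pi}\,\|\nabla w\|^2 .$$
Hence
$$\tfrac12\partial_t\Phi\le-\Big(1-\frac{U\epsilon}{8\pi}\Big)\Psi .$$
Poincaré's inequality in $y$ gives $\Psi\ge\pi^2\Phi$. So $\Phi(t)$ and $\int_t^\infty\Psi$ both decay exponentially.

Returning to (15) and using (14), we find that
$$\partial_t\|s'\|^2+\|\nabla s'\|^2\le c\,(\Phi+\Phi\Psi).$$
Thus $\|s'\|$ decays exponentially too, and so does $\|v\|$.

Finally, (17) now shows that $\int_t^{t+1}\|\nabla v\|^2\to0$. So every sufficiently late unit interval contains a time from which the energy inequality holds and at which $\|\nabla v\|$ is as small as we please. From such a time there is a strong solution on an interval of length $3$, and it coincides with $v$ by weak–strong uniqueness (see [CF]). These intervals cover all large times, so $u$ is eventually smooth. Q.E.D.

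## Appendix: the Logarithm of an Affine Function

The following elementary fact was used in Lemma 7.

**Lemma 8.** *Let $A$ be an affine function that is not identically zero, and let $D$ be a rectangle. Then the mean over $D$ of $\big(\log(\sup_D|A|/|A|)\big)^4$ is at most $c$.*

*Proof.* After an affine change of variables, we may assume that $D$ is the unit square and that $\sup_D|A|=1$.

If $|A_x|$ and $|A_y|$ are both at most $1/8$, then $|A|\ge3/4$ on $D$, and there is nothing to prove.

Otherwise, say, $|A_x|>1/8$. Each horizontal line then meets the set $\{|A|\le e^{-t}\}$ in an interval of length at most $16e^{-t}$. So the mean in question is at most
$$\int_0^\infty4t^3\cdot16e^{-t}\,dt=384 .$$
Q.E.D.
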